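# Zoll magnetic systems near every metric, and their classification on tori of revolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Riemannian metric on a closed oriented surface is a $C^\infty$-limit of conformal metrics that carry a Zoll magnetic function. For metrics of nonpositive curvature, the construction continues from infinitely strong fields to the weakest fields a Zoll system can have. We also determine all rotationally symmetric Zoll magnetic systems on the two-torus, by explicit formulas and with no smallness assumption.

## 1. Introduction

Let $\Sigma$ be a closed connected oriented surface. A *magnetic system* is a pair $(g,b)$ of a smooth metric and a smooth function. Its geodesics are the unit-speed curves with geodesic curvature $b$. The pairs $(g,b)$ and $(\lambda^2g,b/\lambda)$, for constant $\lambda>0$, have the same unparametrized geodesics.

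The system is *Zoll* if the orbits of its flow on the unit tangent bundle are the orbits of a free circle action. The *trivial* Zoll systems are those where the curvature $K$ and the function $b$ are constant and $b^2+K>0$. For every Zoll system the scale-invariant quantity
$$\mathcal K(g,b)=\frac{\big(\int_\Sigma b\,\mu_g\big)^2}{\operatorname{area}(g)}+2\pi\chi(\Sigma)$$
is positive, where $\mu_g$ is the area form (see [BK] and [AB1, §1]).

### Previous results

- Asselle and Benedetti [AB1, Theorem 2.1] constructed the first nontrivial Zoll systems on the torus. The metric is flat, $b$ depends on one variable, and the mean of $b$ lies in a countable set determined by the zeros of the Bessel function $J_1$.
- Asselle, Benedetti and Berti [ABB] used a Nash–Moser scheme to construct rotationally symmetric Zoll systems on the torus with non-flat metric. These are non-explicit small perturbations of trivial systems.
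- Bohr and Paternain [BP, Theorem A] constructed nontrivial Zoll systems in every genus by twistor methods. These are also perturbations of trivial systems, parametrized by a small closed 1-form and a small real number.
- The case $b=0$ occurs only on $S^2$ and is the classical theory of Zoll metrics; see [LM] and its references.

The paper [AB1] asks for explicit symmetric examples with non-flat metric. It also asks about the global structure of the space of Zoll systems, and in particular whether every metric carries a Zoll magnetic function.

### New results

The first theorem needs neither symmetry nor closeness to constant curvature.

**Theorem 1.** *Let $h$ be any smooth metric on $\Sigma$, and let $S$ be its area. There are $R\in(0,\infty]$ and a smooth family of Zoll magnetic systems $(g_r,b_r)$, $0<r<R$, with $g_r$ conformal to $h$, such that:*

1. *The pair $(g_r,rb_r)$ extends smoothly to $r=0$, with value $(h,1)$.*
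2. *For each fixed $r$, the system $(g_r,b_r)$ determines $h$. It is trivial only if $h$ has constant curvature.*
3. $\displaystyle \mathcal K(g_r,b_r)=\frac{S^2}{r^2\big(S-\frac{\pi}{2}\chi(\Sigma)r^2\big)}.$

*In particular, the metrics that carry a positive Zoll magnetic function are $C^\infty$-dense in every conformal class on every closed oriented surface.*

**Theorem 2.** *If $h$ has nonpositive curvature, one can take $R=\infty$. Then $\mathcal K(g_r,b_r)$ takes every positive value exactly once.*

Theorem 1 answers the last question above for a dense set of metrics. We do not decide whether every metric itself carries a Zoll magnetic function. The theorem is consistent with the strong-field rigidity theorem of [AB2], because $g_r$ and $rb_r$ vary with $r$.

Our third result concerns systems $g=dx^2+a(x)^2dy^2$, $b=b(x)$ on the torus, oriented so that $\int b\mu_g\ge0$. By [AB1, §2.2], if such a system is Zoll then
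$$|da/dx|<ab. \tag{1}$$
Rescale $y$ so that the integral of $ab$ over one period is $2\pi$. Then use $s=\int ab\,dx\in\mathbb T:=\mathbb R/2\pi\mathbb Z$ as a coordinate. The system becomes
$$g=\frac{ds^2}{A(s)^2b(s)^2}+A(s)^2dy^2,\qquad b=b(s), \tag{2}$$
with $A,b\in C^\infty(\mathbb T)$ positive, and (1) becomes $|A'|<1$. Let $\mathcal Z$ be the set of pairs of positive functions $(A,b)$ for which (2) is Zoll. As we shall see, the period of $y$ plays no role.

Let $F=\sum F_ke^{iks}\in C^\infty(\mathbb T,\mathbb R)$ have mean $F_0>0$. For $(s,a)\in\mathbb T\times[0,\infty)$ put
$$G(s,a)=\frac{a^2}{2\pi}\int_0^{2\pi}F(s+a\sin\theta)\cos^2\theta\,d\theta,$$
$$M(s,a)=\frac1{2\pi}\int_0^{2\pi}F(s+a\sin\theta)\,d\theta,\qquad N(s,a)=\frac1{2\pi}\int_0^{2\pi}F(s+a\sin\theta)\sin\theta\,d\theta .$$
Define
$$c_*(F)=\max\big(\{0\}\cup\{G(s,a): M(s,a)\le|N(s,a)|\}\big),\qquad \mathcal P=\{(F,c):F_0>0,\ c>c_*(F)\}.$$

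**Theorem 3.** *The number $c_*(F)$ is finite, and it is zero if $F\ge0$. For $(F,c)\in\mathcal P$, the equations*
$$G(s,A(s))=c,\qquad b(s)=\frac{M}{a^2(M^2-N^2)}\bigg|_{(s,A(s))} \tag{3}$$
*define a unique pair of positive smooth functions. The map $(F,c)\mapsto(A,b)$ is a homeomorphism from $\mathcal P$ onto $\mathcal Z$ for the $C^\infty$ topologies. Its inverse is*
$$c=\frac1{4\pi}\int_{\mathbb T}\frac{ds}{b},\qquad F_0=\frac1{2\pi}\int_{\mathbb T}\frac{ds}{A^2b},\qquad F_k=-\frac{|k|}4\int_{\mathbb T}Y_1(|k|A)\,e^{-iks}\frac{ds}{Ab}\quad(k\neq0), \tag{4}$$
*where $Y_1$ is the Bessel function of the second kind. The space $\mathcal Z$ is contractible.*

For example, take $F=1+\varepsilon\cos s$ with $0<|\varepsilon|\le1$, and any $c>0$. The profile $A$ is given by
$$\tfrac12A^2+\varepsilon AJ_1(A)\cos s=c,$$
and the metric is non-flat unless $J_1(\sqrt{2c})=0$.

In general, formula (12) below shows that $G(\cdot,a)$ is constant exactly when $F_kJ_1(ka)=0$ for all $k\ne0$. This is the Bessel condition of [AB1, Theorem 2.1], which is the flat case of Theorem 3.

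### Method and credit

Theorems 1 and 2 rest on the following observation. Let $D_r(z)$ be the disc of area $\pi r^2$ over which every harmonic function has mean equal to its value at $z$. Then the dual curves $\{z:p\in\partial D_r(z)\}$, for $p\in\Sigma$, are the geodesics of a magnetic system.

These discs are the domains of the Hele-Shaw flow with a point source. Hedenmalm and Shimorin [HS] constructed them on real-analytic surfaces of nonpositive curvature. Ross and Witt Nyström [RW] constructed them for small area and smooth metrics. We need smooth dependence on the centre, so we prove the existence statements that we use. The use of the biharmonic Green function in §4 follows the ideas of [HS]. Holomorphic discs were introduced into Zoll problems by LeBrun and Mason [LM], and into the magnetic problem in [BP].

Theorem 3 starts from the Fourier criterion of [AB1, ABB]. It converts this criterion into a linear wave equation, in the spirit of the classical hodograph method.

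## 2. Mean value discs give Zoll systems

The metric $h$ and the orientation make $\Sigma$ a Riemann surface. Let $\mathbb D\subset\mathbb C$ be the closed unit disc, with coordinate $\zeta$, polar angle $\vartheta$ and Lebesgue measure $dm$. Holomorphic and harmonic functions on $\mathbb D$ are understood to be so in the interior and continuous up to the boundary.

**Definition.** A *mean value disc of radius $r>0$* is a holomorphic immersion $\phi:\mathbb D\to\Sigma$, smooth up to the boundary, such that
$$\int_{\mathbb D}f\,\phi^*\mu_h=2\pi t\,f(0)\quad\text{for all harmonic }f,\qquad t:=r^2/2. \tag{5}$$

Let $\mathrm{pr}:S_h\Sigma\to\Sigma$ be the unit tangent bundle of $h$. A *disc family* on $(0,R)$ is a smooth map $(e,r,\zeta)\mapsto\phi_{e,r}(\zeta)$ on $S_h\Sigma\times(0,R)\times\mathbb D$ such that $\phi_{e,r}$ is a mean value disc of radius $r$ and
$$\phi_{e,r}(0)=\mathrm{pr}(e),\qquad\phi_{e,r}'(0)\in\mathbb R_{>0}\,e,\qquad\phi_{\lambda e,r}(\zeta)=\phi_{e,r}(\lambda\zeta)\quad(|\lambda|=1).$$

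We first record a variation formula. Let $\phi$ satisfy (5), and write $\phi^*\mu_h=\nu\,dm$. A variation of $\phi$ through holomorphic maps has the form $\dot\phi=\xi\phi'$ with $\xi$ holomorphic. Regarding $\xi$ as a vector field, we have $\dot\nu=\operatorname{div}(\nu\xi)$.

Let $f$ be a holomorphic polynomial. Integrating by parts and applying (5) to $\xi f'$ gives
$$\int_{\mathbb D}f\dot\nu\,dm=\int_{\partial\mathbb D}f\,\nu\operatorname{Re}(\bar\zeta\xi)\,d\vartheta-2\pi t\,\xi(0)f'(0). \tag{6}$$

**Proposition 4.** *Given a disc family, let $\hat g_t$ be the metric conformal to $h$ in which the vectors $\phi'_{e,r}(0)$ have length $2t$. There is a smooth family of functions $\hat b_t$ such that each $(\hat g_t,\hat b_t)$ is Zoll. Moreover,*
$$\partial_t\hat g_t=2\hat b_t\hat g_t,\qquad\partial_t(\hat b_t\mu_{\hat g_t})=-K_{\hat g_t}\mu_{\hat g_t}. \tag{7}$$

*Proof.* The metric is well defined because the family is equivariant under rotation. Write $\phi_{e,r}'(0)=2t\,iv$. The map $e\mapsto v$ identifies each slice of $S_h\Sigma\times(0,R)$ with the unit tangent bundle of $\hat g_t$.

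On $S_h\Sigma\times(0,R)$, let $V$ generate the fibre rotations, and put
$$\alpha=\hat g_t(v,d\,\mathrm{pr}\,\cdot),\qquad\alpha^\perp=\hat g_t(iv,d\,\mathrm{pr}\,\cdot),\qquad\Phi(e,r)=\phi_{e,r}(1).$$
Then $\iota_Vd\alpha=\alpha^\perp$ and $d\Phi(V)=i\phi'(1)$.

A tangent vector $Z$ gives a variation $\dot\phi=\xi\phi'$, with $\dot t=dt(Z)$. By (5), the left side of (6) equals $2\pi\dot tf(0)$. Taking $f=\zeta^n$, $n\geq0$, determines all Fourier coefficients of the real function $\nu\operatorname{Re}(\bar\zeta\xi)$. The result is
$$\nu\operatorname{Re}(\bar\zeta\xi)=\dot t+2t\operatorname{Re}\big(\bar\zeta\xi(0)\big)\quad\text{on }\partial\mathbb D.$$

Since $d\,\mathrm{pr}(Z)=\xi(0)\,2t\,iv$, we have $\alpha^\perp(Z)=2t\operatorname{Re}\xi(0)$. Also $\Phi^*\mu_h(V,Z)=-\nu(1)\operatorname{Re}\xi(1)$. Evaluating the last display at $\zeta=1$ therefore gives
$$\iota_V(\Phi^*\mu_h+d\alpha)=-dt. \tag{8}$$

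*The Zoll property.* On a slice $t=\text{const}$, the form $\Phi^*\mu_h+d\alpha$ is closed and annihilates $V$. Hence it equals $\mathrm{pr}^*\beta_t$ for a 2-form $\beta_t=:\hat b_t\mu_{\hat g_t}$ on $\Sigma$. Thus, on the slice,
$$\omega_t:=d\alpha-\mathrm{pr}^*(\hat b_t\mu_{\hat g_t})=-\Phi^*\mu_h. \tag{9}$$

The form $\omega_t$ is the restriction of the twisted symplectic form to the unit tangent bundle. It vanishes nowhere. Its kernel is spanned by the generator $X+\hat b_tV$ of the magnetic flow, where $X$ is the geodesic vector field.

By (9), the restriction of $\Phi$ to the slice is a submersion, and the components of its fibres are the magnetic orbits. The slice is compact, so by Ehresmann's theorem these components are the fibres of a circle bundle. This bundle is oriented by the flow, so its fibres are the orbits of a free circle action.

*The evolution equations.* In a holomorphic chart $z=x+iy$, write $\hat g_t=e^{2u}|dz|^2$ and $v=e^{-u+i\theta}$. In the coordinates $(z,\theta,t)$ we have $V=\partial_\theta$ and $\alpha=e^u(\cos\theta\,dx+\sin\theta\,dy)$.

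By (8), the closed form $\Phi^*\mu_h+d\alpha-dt\wedge d\theta$ annihilates $V$. It therefore equals $\beta_t+dt\wedge\eta_t$, for 1-forms $\eta_t$ on the chart satisfying $\partial_t\beta_t=d\eta_t$. Hence
$$\Phi^*\mu_h=-\omega_t+dt\wedge\big(d\theta+\eta_t-(\partial_tu)\alpha\big).$$
The square of the left side is zero, so $d\theta+\eta_t-(\partial_tu)\alpha$ vanishes on $X+\hat b_tV$. Now
$$X=e^{-u}\big(\cos\theta\,\partial_x+\sin\theta\,\partial_y+(u_y\cos\theta-u_x\sin\theta)\partial_\theta\big).$$
Comparing Fourier modes in $\theta$ gives $\hat b_t=\partial_tu$ and $\eta_t=u_xdy-u_ydx$. Since $d\eta_t=-K_{\hat g_t}\mu_{\hat g_t}$, this proves (7). ∎

Locally, (7) is the dispersionless Toda equation $\partial_t^2e^{2u}=2\Delta u$. The link between Hele-Shaw flow and the dispersionless Toda hierarchy is known from [MWZ].

## 3. Proof of Theorem 1

Let $U\subset\mathbb C$ be a holomorphic chart, or the universal cover of $\Sigma$ if the genus is positive. Write $h=\rho|dz|^2$ on $U$. For $\phi=z+r\psi$ with $\psi(0)=0$, condition (5) becomes
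$$\int_{\mathbb D}f\,\rho(z+r\psi)|\psi'|^2\,dm=\pi f(0)\quad\text{for all harmonic }f. \tag{10}$$
This equation also makes sense at $r=0$.

Let $\mathcal A$ be the real Banach space of holomorphic functions $\psi\in C^{1,1/2}(\mathbb D)$ with $\psi(0)=0$, with a rotation-invariant norm.

**Lemma 5.** *Let $\psi_0\in\mathcal A$ be a smooth immersion solving (10) for $(z_0,r_0)$, where $r_0\ge0$, and let $\theta_0=\arg\psi_0'(0)$. For $(z,r,\theta)$ near $(z_0,r_0,\theta_0)$, there is a unique solution $\psi_{z,r,\theta}$ of (10) near $\psi_0$ in $\mathcal A$ with $\arg\psi'(0)=\theta$. It is an immersion, and it is jointly smooth in $(z,r,\theta,\zeta)$ up to $\partial\mathbb D$.*

*Proof.* For $\nu\in C^{1/2}(\mathbb D)$, solve $\Delta W=\nu$ with $W|_{\partial\mathbb D}=0$, and let $\mathsf B\nu$ be the outer normal derivative of $W$. By Schauder theory, $\mathsf B:C^{1/2}(\mathbb D)\to C^{1,1/2}(\partial\mathbb D)$ is bounded. Green's formula gives $\int_{\mathbb D}f\nu\,dm=\int_{\partial\mathbb D}f\,\mathsf B\nu\,d\vartheta$ for harmonic $f$. So we must solve
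$$\Big(\mathsf B\big(\rho(z+r\psi)|\psi'|^2\big),\ \arg\psi'(0)\Big)=\big(\tfrac12,\theta\big).$$
The left side is a smooth function of $(z,r,\psi)$ with values in $C^{1,1/2}(\partial\mathbb D,\mathbb R)\times\mathbb R$.

Multiplication by $\psi_0'$ is an automorphism of $\mathcal A$, so we may write variations of $\psi$ as $\xi\psi_0'$ with $\xi\in\mathcal A$. Put $\nu_0=\rho(z_0+r_0\psi_0)|\psi_0'|^2$, which is smooth and positive. Apply (6) to $\psi_0$ and the area form $\rho(z_0+r_0\,\cdot)\,dm$. Since $\xi(0)=0$, the derivative with respect to $\psi$ is
$$\xi\longmapsto\big(\nu_0\operatorname{Re}(\xi/\zeta)|_{\partial\mathbb D},\ \operatorname{Im}\xi'(0)\big).$$

This is an isomorphism. Indeed, a holomorphic function is determined by its real part on $\partial\mathbb D$ and its imaginary part at $0$, and harmonic conjugation is bounded on $C^{1,1/2}$ by Privalov's theorem. The implicit function theorem gives existence, uniqueness in a ball about $\psi_0$, and smooth dependence on the parameters as a map into $\mathcal A$. Functions near $\psi_0$ are immersions.

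It remains to prove smoothness in $\zeta$. Shrink the parameter neighbourhood so that the solutions lie in the ball of half the radius. Rotations act isometrically on $\mathcal A$, and they act continuously on the smooth function $\psi_0$. Thus, for small $\tau$, the rotated solution stays in the original ball, and uniqueness gives
$$\psi_{z,r,\theta}(e^{i\tau}\zeta)=\psi_{z,r,\theta+\tau}(\zeta).$$
For each fixed $\zeta\in\partial\mathbb D$, the right side is smooth in $(z,r,\theta,\tau)$. So the boundary values are jointly smooth, and hence so are their holomorphic extensions. ∎

**Construction of the family.** At $r=0$, for an $h$-unit vector $e$ at $z$, the function $\psi(\zeta)=\zeta e$ solves (10). Lemma 5 extends these solutions to a germ of a smooth family at each point of $S_h\Sigma\times\{0\}$.

A holomorphic change of chart $\kappa$ replaces $\psi$ by
$$\frac{\kappa(z+r\psi)-\kappa(z)}r=\psi\int_0^1\kappa'(z+\tau r\psi)\,d\tau.$$
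This is smooth at $r=0$, and there it equals the corresponding linear solution in the new chart. By the uniqueness in Lemma 5, the germs are compatible with one another and with rotations of $\zeta$. Since $S_h\Sigma$ is compact, they define a disc family on some interval $(0,R)$, and this family is smooth up to $r=0$.

Apply Proposition 4 and set
$$g_r=r^{-2}\hat g_t,\qquad b_r=r\hat b_t,\qquad t=r^2/2.$$
These systems are Zoll, and $g_r$ is conformal to $h$.

**Proof of (1).** We have $\phi_{e,r}'(0)=r\ell\,e$, where $\ell>0$ is smooth on $\Sigma\times[0,R)$ and $\ell=1$ at $r=0$. Hence $g_r=\ell^{-2}h$ extends smoothly, with value $h$.

On the slices, $\alpha=(r/\ell)\,h(-ie,d\,\mathrm{pr}\,\cdot)$. This form extends smoothly to $r=0$ and vanishes there. Also $\Phi=\mathrm{pr}$ at $r=0$. By (9), the form $\beta_t=rb_r\mu_{g_r}$ extends smoothly in $r$, with value $\mu_h$. Thus $rb_r$ extends smoothly with value $1$.

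**Proof of (2).** Fix a metric $h_0$ in the conformal class of $g_r$, and write $\hat g_t=e^{2u}h_0$. By (7),
$$\partial_t^2u=e^{-2u}(\Delta_{h_0}u-K_{h_0})-2(\partial_tu)^2,\qquad\partial_tu=\hat b_t.$$
The difference of two smooth solutions satisfies a homogeneous linear wave equation with smooth coefficients. By the energy inequality, the Cauchy data $(\hat g_{t_0},\hat b_{t_0})$ therefore determine $\hat g_t$ for $0<t\le t_0$. So they determine $h=\lim_{t\to0}\hat g_t/(2t)$.

Suppose these data have constant curvature $\hat K$ and constant magnetic function $\hat b$. Then uniqueness gives
$$\hat g_t=\big(1+2\hat b(t-t_0)-\hat K(t-t_0)^2\big)\hat g_{t_0}$$
as long as the factor is positive. Since $\hat g_t$ is nondegenerate, this holds on all of $(0,t_0]$. Hence $h$ has constant curvature.

**Proof of (3).** By (1), $\int\beta_t\to S$ and $\operatorname{area}(\hat g_t)\to0$ as $t\to0$. Integrating (7) and using Gauss–Bonnet gives
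$$\int_\Sigma\beta_t=S-2\pi\chi t,\qquad\operatorname{area}(\hat g_t)=2St-2\pi\chi t^2.$$
Therefore $\mathcal K=S^2/(2St-2\pi\chi t^2)$, as claimed. ∎

## 4. Proof of Theorem 2

Assume $K_h\le0$. Let $\mathcal M$ be the set of all mean value discs, with the $C^\infty$ topology. Let $\Pi:\mathcal M\to S_h\Sigma\times(0,\infty)$ record the direction of $\phi'(0)$ and the radius. By Lemma 5, applied on the universal cover $U$, the map $\Pi$ is a local homeomorphism with smooth local inverses.

It suffices to show that $\Pi$ is proper. In that case it is a covering map, and the section over $S_h\Sigma\times(0,R)$ from §3 extends by homotopy lifting to $S_h\Sigma\times(0,\infty)$. The extension is smooth by Lemma 5, and it is equivariant by uniqueness of lifts. So it is a disc family on $(0,\infty)$, and the arguments of §3 apply to it. Finally, since $\chi\le0$, the function in Theorem 1(3) decreases strictly from $\infty$ to $0$.

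To prove properness, consider lifted mean value discs $\phi:\mathbb D\to U$ with $\phi(0)$ in a fixed compact set and $r$ in a fixed compact subset of $(0,\infty)$. Constants below are uniform over these discs. Put $\nu=\rho(\phi)|\phi'|^2$. Since $K_h\le0$, the function $\log\nu$ is subharmonic, and hence so is $\nu$.

**Step 1: a $C^{1/2}$ bound.** Let $\delta=1-|\zeta|>0$, and choose $\zeta_1\in\partial\mathbb D$ with $|\zeta_1-\zeta|=\delta$. The Poisson kernel $f(\eta)=(1-|\eta|^2)/|\zeta_1-\eta|^2$ is at least $2/(9\delta)$ on the disc of radius $\delta/2$ about $\zeta$.

Applying (5) to dilates of $f$ and using Fatou's lemma gives $\int f\nu\,dm\le\pi r^2$. By the sub-mean-value inequality,
$$\nu(\zeta)\le\frac{18r^2}{1-|\zeta|}.$$
The images of the radii of $\mathbb D$ thus have bounded $h$-length. Since $h$ is complete on $U$, the image $\phi(\mathbb D)$ lies in a fixed compact set. Hence $|\phi'(\zeta)|\le C(1-|\zeta|)^{-1/2}$.

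By the Hardy–Littlewood theorem [Du, Theorem 5.1], the $C^{1/2}$ seminorm of a holomorphic function $q$ is at most a constant times $\sup(1-|\zeta|)^{1/2}|q'(\zeta)|$. So $\phi$ and $w:=\rho\circ\phi$ are bounded in $C^{1/2}$, and $w\ge1/C$.

**Step 2: bounds on all derivatives.** Consider the derivative of the Bergman projection, and an associated seminorm:
$$Tf(\zeta)=\frac2\pi\int_{\mathbb D}\frac{\bar\eta f(\eta)}{(1-\zeta\bar\eta)^3}\,dm(\eta),\qquad\|f\|_*=\sup_{|\zeta|<1}(1-|\zeta|)^{1/2}|Tf(\zeta)|.$$
For holomorphic $q$ we have $Tq=q'$. We use the inequality $|\zeta-\eta|\le|1-\zeta\bar\eta|$ and the standard estimate [HKZ, Theorem 1.7]
$$\int_{\mathbb D}|1-\zeta\bar\eta|^{-5/2}dm(\eta)\le C(1-|\zeta|)^{-1/2}.$$
Applying $T$ to $f-f(\zeta)$ and to $(w-w(\zeta))q$, we obtain
$$\|f\|_*\le C\|f\|_{C^{1/2}},\qquad|T(wq)(\zeta)-w(\zeta)q'(\zeta)|\le C\|q\|_\infty(1-|\zeta|)^{-1/2}.$$

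For smooth holomorphic $q$, the Hardy–Littlewood theorem now gives $\|q\|_{C^{1/2}}\le C(\|wq\|_*+\|q\|_\infty)$. Moreover, $\|q\|_\infty\le\varepsilon\|q\|_{C^{1/2}}+\max_{|\zeta|\le1-\varepsilon^2}|q|$. Choosing $\varepsilon$ small, we find a fixed $\sigma<1$ such that
$$\|q\|_{C^{1/2}}\le C\Big(\|wq\|_*+\max_{|\zeta|\le\sigma}|q|\Big). \tag{11}$$

Apply (5) to $f=\zeta^n/\phi'$ and take complex conjugates. This gives $\int\bar\zeta^nw\phi'\,dm=0$ for all $n\ge1$. The same holds for every angular derivative of $w\phi'$. Expanding the kernel of $T$ in powers of $\bar\eta$, we get
$$T\big(\partial_\vartheta^k(w\phi')\big)=0\qquad(k\ge0).$$

Suppose that $\phi$ is bounded in $C^{k,1/2}$, and put $q=\partial_\vartheta^k\phi'=(i\zeta\partial_\zeta)^k\phi'$. By the Leibniz rule,
$$\|wq\|_*\le C_k\sum_{j=1}^k\big\|\partial_\vartheta^jw\cdot\partial_\vartheta^{k-j}\phi'\big\|_{C^{1/2}},$$
and the right side is bounded. (The sum is empty if $k=0$.) The interior term in (11) is bounded by Cauchy's estimates. Thus $q$ is bounded in $C^{1/2}$, and $\phi$ is bounded in $C^{k+1,1/2}$. By induction from Step 1, all derivatives of $\phi$ are bounded.

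**Step 3: a lower bound for $|\phi'|$.** Solve $\Delta W=\nu-r^2$ with $W|_{\partial\mathbb D}=0$. By (5) and Green's formula, $\partial_nW=0$ on $\partial\mathbb D$. Also $\Delta^2W=\Delta\nu\ge0$.

By Boggio's theorem, the Green function of $\Delta^2$ on the disc with these boundary conditions is positive (see [GGS]). Hence $W\ge0$. It follows that on $\partial\mathbb D$,
$$\nu-r^2=\Delta W=\partial_n^2W\ge0 .$$
So $|\phi'|\ge1/C$ on $\partial\mathbb D$. The maximum principle for $1/\phi'$ gives the same bound on $\mathbb D$.

By Steps 2 and 3, every sequence of these discs has a subsequence converging in $C^\infty$ to an immersion that satisfies (5). Thus $\Pi$ is proper. ∎

## 5. Proof of Theorem 3

The standard facts on Bessel functions used here can be found in [Wa].

### 5.1 The Zoll criterion

The following criterion is essentially that of [AB1, ABB]. We include its proof.

**Lemma 6.** *Let $A,b>0$ and $|A'|<1$. The system (2) is Zoll if and only if*
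$$\int_{\mathbb T}J_1(|k|A)\,e^{-iks}\frac{ds}{Ab}=0\quad\text{for all }k\ne0.$$

*Proof.* Let $\theta$ be the angle between the velocity and $\partial_s$. The equations of motion are
$$\dot s=Ab\cos\theta,\qquad\dot y=\frac{\sin\theta}A,\qquad\dot\theta=b(1-A'\sin\theta)>0.$$
The function $I=s-A(s)\sin\theta$ is a first integral. For fixed $\theta$, the map $s\mapsto I$ is a diffeomorphism of $\mathbb T$. After one turn of $\theta$, the coordinate $s$ returns to its initial value, while $y$ changes by
$$D(I)=\int_0^{2\pi}\frac{\sin\theta}{Ab}\frac{\partial s}{\partial I}\,d\theta.$$
Changing variables from $I$ to $s$ gives
$$\int_{\mathbb T}D(I)e^{-ikI}dI=2\pi i\int_{\mathbb T}J_1(kA)e^{-iks}\frac{ds}{Ab}.$$
In particular, $D$ has mean zero.

If all orbits close, the continuous function $D$ takes values in the rational multiples of the period of $y$. It is then constant, and hence zero. Conversely, if $D=0$, the flow reparametrized by $\theta$ is a free circle action. Since $J_1$ is odd, the lemma follows. ∎

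### 5.2 The map (3) is well defined

The integral representations of $J_0$ and $J_1$ give
$$G=\frac{F_0a^2}2+\sum_{k\ne0}F_k\frac{aJ_1(|k|a)}{|k|}e^{iks},\qquad M=\sum_kF_kJ_0(ka)e^{iks},\qquad N=i\sum_kF_kJ_1(ka)e^{iks}. \tag{12}$$
Hence $G_a=aM$ and $G_s=aN$. Since $|J_0(x)|+|J_1(x)|\le C|x|^{-1/2}$, we also have
$$|M-F_0|+|N|\le C_0\,a^{-1/2}\|F\|_{C^1}.$$
The set $\{M\le|N|\}$ is therefore compact and contained in $\{a\le a_F\}$, where $a_F=(C_0\|F\|_{C^1}/F_0)^2$. It follows that
$$c_*(F)<\bar c(F):=1+a_F^2\|F\|_\infty. \tag{13}$$

If $F\ge0$, then $M\pm N=\frac1{2\pi}\int F(s+a\sin\theta)(1\pm\sin\theta)\,d\theta$. Both quantities are positive unless $F$ vanishes on $[s-a,s+a]$, and in that case $G(s,a)=0$. Thus $c_*(F)=0$.

Now let $(F,c)\in\mathcal P$. We have $G(s,0)=0<c$, and $G(s,a)\to\infty$ as $a\to\infty$. At every point of $\{G=c\}$ we have $M>|N|$, and so $G_a>0$. Hence for each $s$ there is exactly one root $A(s)$. It is smooth, and $|A'|=|N|/M<1$. The function $b$ in (3) is smooth and positive. By the implicit function theorem, $(A,b)$ depends continuously on $(F,c)$ in the $C^\infty$ topology.

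### 5.3 A linear wave equation

Let $(A,b)$ be any pair of positive functions with $|A'|<1$. Let $\Gamma\subset\mathbb T\times(0,\infty)$ be the graph of $A$. Consider the Cauchy problem
$$w_{aa}-\frac{w_a}a=w_{ss},\qquad w|_\Gamma=0,\qquad(w_a\,ds+w_s\,da)|_\Gamma=\frac{ds}{Ab}. \tag{14}$$
Equivalently, on $\Gamma$ we prescribe $w=0$ and
$$w_a=\frac1{Ab(1-A'^2)},\qquad w_s=-A'w_a. \tag{15}$$

In the covering half-plane, each characteristic $s\pm a=\text{const}$ meets $\Gamma$ exactly once, and transversally. The characteristic triangle between any point and $\Gamma$ is a compact subset of $\{a>0\}$. By the standard theory of linear hyperbolic equations, (14) has a unique smooth solution on all of $\mathbb T\times(0,\infty)$.

The Fourier coefficients of $w$ in $s$ solve Bessel-type equations, so
$$w_0(a)=\frac{p_0a^2}2-q_0,\qquad w_k(a)=a\big(p_kJ_1(|k|a)+q_kY_1(|k|a)\big)\quad(k\ne0).$$
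If $H$ is another solution of the differential equation in (14), then the 1-form
$$\frac1a\big[(Hw_a-wH_a)\,ds+(Hw_s-wH_s)\,da\big]$$
is closed. Comparing its integrals over $\Gamma$ and over a circle $a=\text{const}$ gives
$$\int_{\mathbb T}\frac{H(s,A(s))}{A}\,\frac{ds}{Ab}=\int_{\mathbb T}\frac{Hw_a-wH_a}a\,ds .$$

Take successively $H=1$, $a^2$, $aJ_1(|k|a)e^{-iks}$ and $aY_1(|k|a)e^{-iks}$. Using the Wronskian $J_1Y_1'-J_1'Y_1=2/(\pi x)$, we obtain
$$\begin{aligned}
p_0&=\frac1{2\pi}\int_{\mathbb T}\frac{ds}{A^2b},&\qquad q_0&=\frac1{4\pi}\int_{\mathbb T}\frac{ds}b,\\
p_k&=-\frac14\int_{\mathbb T}Y_1(|k|A)e^{-iks}\frac{ds}{Ab},&\qquad q_k&=\frac14\int_{\mathbb T}J_1(|k|A)e^{-iks}\frac{ds}{Ab}.
\end{aligned} \tag{16}$$
By Lemma 6, *the pair $(A,b)$ is Zoll if and only if $q_k=0$ for all $k\ne0$.*

Suppose now that $(A,b)$ comes from $(F,c)\in\mathcal P$. Along $\Gamma$,
$$G_a\,ds+G_s\,da=A\,\frac{M^2-N^2}M\,ds=\frac{ds}{Ab}.$$
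Together with (12), this shows that $w=G-c$ solves (14). By (12) again, $q_k=0$ for $k\neq0$, so $(A,b)\in\mathcal Z$. Comparing (12) with (16) gives the formulas (4). In particular, the map $\mathcal P\to\mathcal Z$ is injective.

### 5.4 Every Zoll pair arises

Let $(A,b)\in\mathcal Z$. By (1), $|A'|<1$. Define $c$ and the numbers $F_k$ by (4). Then $c>0$, $F_0>0$ and $F_{-k}=\overline{F_k}$.

Write $Y_1(x)=\operatorname{Im}(e^{ix}\sigma(x))$, where by Hankel's expansion $\sigma^{(j)}(x)=O(x^{-1/2-j})$ as $x\to\infty$. The phases $\pm|k|A(s)-ks$ in (4) have derivative at least $|k|(1-\max|A'|)$ in absolute value. Repeated integration by parts gives $F_k=O(|k|^{-n})$ for every $n$, uniformly along any convergent sequence in $\mathcal Z$. Thus $F=\sum F_ke^{iks}$ is smooth and real, and $(F,c)$ depends continuously on $(A,b)$.

By (12) and (16), the solution of (14) is $w=G-c$. It remains to prove $c>c_*(F)$, which we deduce from two claims.

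*Claim 1: $M>|N|$ on and above $\Gamma$.*

Put $P_\pm=w_a\pm w_s=a(M\pm N)$. By (15), both functions are positive on $\Gamma$. They satisfy
$$(\partial_a\mp\partial_s)P_\pm=\frac{P_++P_-}{2a}.$$
If the claim fails, choose a point above $\Gamma$ with $\min(P_+,P_-)\le0$ and with $a$ minimal. Along the two characteristics from $\Gamma$ up to this point, the right side is positive before the endpoint. So both $P_\pm$ are positive at the point, a contradiction.

*Claim 2: $w<0$ strictly below $\Gamma$.*

The function $W=a^{-1/2}w$ satisfies $W_{aa}-W_{ss}=\frac3{4a^2}W$. The functions $Q_\pm=W_a\pm W_s$ are positive on $\Gamma$, and
$$(\partial_a\mp\partial_s)Q_\pm=\frac3{4a^2}W.$$
Suppose that $\min(Q_+,Q_-)\le0$ somewhere below $\Gamma$, and choose such a point with $a$ maximal. At all points below $\Gamma$ with larger $a$ we have $W_a>0$. Since $W|_\Gamma=0$, we have $W<0$ at those points.

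Hence each $Q_\pm$ decreases along its characteristic from the chosen point up to $\Gamma$, where it is positive. So both are positive at the chosen point, a contradiction. Therefore $W_a>0$ everywhere below $\Gamma$, and $W<0$ there. This proves Claim 2.

By Claim 1, the compact set $\{M\le|N|\}$ lies strictly below $\Gamma$. By Claim 2 and the identity $G(s,0)=0$, we have $G<c$ on this set. Thus $(F,c)\in\mathcal P$. The Cauchy data in (14) show that (3) holds. So $\mathcal P\to\mathcal Z$ is surjective, with continuous inverse.

Finally, the function $\bar c$ in (13) is continuous. Moving $c$ linearly to $\bar c(F)$ is a deformation retraction of $\mathcal P$ onto the graph of $\bar c$. This graph is homeomorphic to the convex set $\{F:F_0>0\}$. Hence $\mathcal P$ and $\mathcal Z$ are contractible. ∎
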